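\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defe}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bR}{\mathbb R}\nc{\bC}{\mathbb C}\nc{\bZ}{\mathbb Z}\nc{\bP}{\mathbb P}
\nc{\bX}{\mathbb X}\nc{\bD}{\mathbf D}\nc{\one}{\mathbf 1}
\nc{\cO}{\mathcal O}\nc{\cK}{\mathcal K}\nc{\cA}{\mathcal A}\nc{\cB}{\mathcal B}
\nc{\cH}{\mathcal H}\nc{\cW}{\mathcal W}\nc{\cZ}{\mathcal Z}\nc{\cL}{\mathcal L}
\nc{\fv}{\mathfrak v}\nc{\fm}{\mathfrak m}\nc{\Sl}{\mathfrak{sl}}\nc{\fsp}{\mathfrak{sp}}
\nc{\Gr}{\mathrm{Gr}}\nc{\Sat}{\mathrm{Sat}}\nc{\Rep}{\mathrm{Rep}}\nc{\IC}{\mathrm{IC}}
\nc{\Hom}{\mathrm{Hom}}\nc{\Ext}{\mathrm{Ext}}\nc{\Sym}{\operatorname{Sym}}
\nc{\Perf}{\mathrm{Perf}}\nc{\Ind}{\operatorname{Ind}}\nc{\Bun}{\mathrm{Bun}}
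\nc{\GL}{\mathrm{GL}}\nc{\SO}{\mathrm{SO}}\nc{\std}{\mathrm{std}}
\nc{\ca}{\check\alpha}\nc{\tD}{\widetilde\Delta}
\nc{\tti}{\mathbin{\widetilde\times}}
\nc{\sfa}{\mathsf a}\nc{\sfb}{\mathsf b}\nc{\sfc}{\mathsf c}\nc{\sfd}{\mathsf d}\nc{\sfz}{\mathsf z}

\begin{document}
\title{Derived Satake equivalence for all real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Satake category of an arbitrary connected real reductive group in Langlands dual terms. Its heart is the category of representations of an explicit quantum supergroup at a fourth root of unity, confirming a prediction of Chen and Nadler. The whole equivariant derived category consists of the perfect modules over an explicit polynomial algebra that are equivariant for this supergroup. Through Matsuki duality, this gives a spectral description of sheaves on the moduli of bundles on the real projective line.
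\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over $\bR$ and let $X$ be the associated complex symmetric variety. Matsuki duality for loop groups \cite{N1,CY3} matches spherical orbits on a loop space of $X$, and their equivariant local systems, with $G$-bundles on a real form of $\bP^1$. It compares the automorphic sides of relative Langlands duality \cite{BZSV} and of geometric Langlands for real groups \cite{BZN}, and it leaves open what their common spectral side is.

For the twistor $\bP^1$ there is an abelian answer and a conjectural derived one \cite{CY2,C}. For the real projective line, Chen and Nadler \cite{CN} identified both automorphic sides with the real Satake category
\[
D(G)=D^b_{G(\bR[\![t]\!])}(\Gr),\qquad \Gr=G(\bR(\!(t)\!))/G(\bR[\![t]\!]).
\]
They asked for a spectral description of all of $D(G)$, and they predicted that its heart is governed by a quantum supergroup at a root of unity. In this paper we give such a description for every $G$.

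\subsection{Main results}
\subsubsection{}
Let $\Sigma$ be the restricted root system of $G$, with multiplicities $m_\alpha$, and let $M$ be a minimal Levi subgroup. Components of $\Gr$ with odd-dimensional orbits have no preferred middle perversity. We therefore keep all shifts, and work with monoidal categories
\[
\Sat=\bigoplus_{n\in\bZ}\Sat_n\ \subset\ \bD=\bigoplus_{n\in\bZ}D_n,
\qquad\text{where } D(G)=D_0\oplus D_1
\]
and $\Sat_n$ is the category of perverse sheaves in $D_n$.

In Definition \ref{d:U} we present a Hopf superalgebra $U$. Each simple root $\alpha\in\Sigma$ contributes a pair of even generators. It also contributes two pairs of odd generators if $m_\alpha=1$, and one pair if $m_\alpha>1$ is odd. We write $\Rep(U)$ for the category of finite-dimensional weight modules.

\begin{thm}\label{main1}
The weight functor $\omega$ lifts to an equivalence of monoidal categories
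\[
\Sat\simeq\Rep(U).
\]
\end{thm}

This is Theorem \ref{t:abelian} in the text.

\subsubsection{}
Setting the odd generators equal to zero gives a reductive group $\check H$, whose representations are $U$-modules; see Section \ref{ss:Z}. For a graded representation $\fv$ of $\check H$, let $\Sym\fv$ be the polynomial algebra on $\fv$ with zero differential. Let $\Perf_U(\Sym\fv)$ be the thick subcategory generated by the objects $Y\otimes\Sym\fv$, $Y\in\Rep(U)$, in the derived category of $U$-equivariant dg modules. Our main result is the following.

\begin{thm}\label{main2}
There is a finite-dimensional graded representation $\fv$ of $\check H$ with character
\begin{equation}\label{eq:v}
\sum_k s^k\operatorname{ch}\fv^k=\sum_j s^{k_j}
+\sum_{\substack{2\alpha\notin\Sigma\\ m_\alpha>1}}s^{m_\alpha}e^{\ca}
+\sum_{2\alpha\in\Sigma}\bigl(s^{m_\alpha/2+1}+s^{m_\alpha/2+m_{2\alpha}}\bigr)e^{\ca/2},
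\end{equation}
where $\alpha$ runs over indivisible roots and the $k_j$ are the degrees of the generators of $H^*(BM(\bR))$. There is an equivalence of dg module categories over $\Sat\simeq\Rep(U)$
\[
\bD\simeq\Perf_U(\Sym\fv)
\]
sending a perverse sheaf $A$ to $\omega(A)\otimes\Sym\fv$.
\end{thm}

The character is computed in Proposition \ref{p:char} and the equivalence is Theorem \ref{t:derived}. Both $U$ and $\fv$ can be read off from the restricted root data and $M(\bR)$. If $G$ is split then $\fv=0$, so $D(G)$ is the derived category of its heart.

\subsubsection{}
Combined with \cite{CN}, Theorem \ref{main2} describes both sides of untwisted Matsuki duality.

\begin{thm}\label{main3}
Assume that $G(\bR)$ is connected. The relative Satake category of $X$ and the category of sheaves on $\Bun_G(\bP^1_\bR)$, with the finiteness conditions of Section \ref{s:bun}, are equivalent to the summand $n\in\{0,1\}$ of $\Perf_U(\Sym\fv)$.
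\end{thm}

\begin{rem}
We do not prove that the derived equivalence is monoidal, or that it is compatible with the action of the whole derived Satake category of $G_\bC$. Nor do we treat the part of the conjecture in \cite{CN} that compares braidings on the real and symmetric sides.
\end{rem}

\subsection{Earlier work and methods}
Nadler \cite{N2} identified a semisimple subcategory of $\Sat_0$ with the representations of a reductive group. Macerato and Taylor \cite{MT} found the principal block of quantum $\mathrm{SL}_2$ at a fourth root of unity on the odd component for $\mathrm{PGL}_2(\bR)$. Further work in that direction is announced in \cite{CY1}. Derived equivalences are known for complex groups \cite{BF}, for $\GL_n(\mathbb H)$ \cite{CMNO}, for the Lorentzian and octonionic groups of \cite{CO}, and for $\mathrm U(p,q)$ \cite{CDMN}, with further compatibilities. For connected $G(\bR)$, the subcategory generated by the unit under Hecke operators is described in \cite{CY1,CN} by a formal Ext algebra, which is not computed there. Theorem \ref{main2} includes all local systems, and it includes the symmetric varieties with roots of type $N$, which lie outside the conjectures of \cite{BZSV}.

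We use weight functors and fusion as in \cite{MV,N2}. That comparing fusion with convolution gives a braiding is pointed out in \cite{CN}. We compute its diagonal part, and use it to determine rank one by the method of \cite{FRT}. The passage to higher rank is modelled on Steinberg's proof of the isomorphism theorem \cite{St}, and uses the crystals of \cite{BG}.

For the derived statement we study the natural endomorphisms of negative degree of $\omega$. They are controlled by a Hopf algebra that is Koszul dual to the Ext algebra we want, and its primitive elements come from rank one. Formality follows from Nadler's specialization functor and fusion.

\subsection{Organization}
Section \ref{s:gr} contains the geometry and Section \ref{s:U} defines $U$. The abelian and derived equivalences are proved in Sections \ref{s:ab} and \ref{s:der}. Section \ref{s:bun} treats real bundles, and Section \ref{s:ex} gives examples.

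\section{Real affine Grassmannians}\label{s:gr}
\subsection{Group data}
All sheaves have complex coefficients. Fix a maximal split torus $S$ and a minimal parabolic $P=MN$, with $M=Z_G(S)$. Put $\Lambda=X_*(S)$ and $2\rho=\sum_{\alpha>0}m_\alpha\alpha$. Let $W$ be the Weyl group of $\Sigma$ and $w_0$ its longest element. We write $\mu\le\lambda$ if $\lambda-\mu$ is a nonnegative real combination of simple coroots. We call $\lambda$ \emph{deep} if $\langle\alpha,\lambda\rangle$ is sufficiently large for every simple $\alpha$.

Let $\alpha$ be simple, with Levi subgroup $L_\alpha\supset M$. Then $\langle\rho,\ca\rangle=m_\alpha+2m_{2\alpha}$. If $2\alpha\in\Sigma$, then $m_\alpha$ is even, $m_{2\alpha}$ is odd and $\ca/2\in\Lambda$. Put $\lambda_\alpha=\ca/2$ in this case and $\lambda_\alpha=\ca$ otherwise. We call $\alpha$ \emph{even} or \emph{odd} according to the parity of $m_\alpha$.

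The group $\pi=\pi_0(M(\bR))$ is a quotient of $\pi_0(S(\bR))$ \cite[14.4]{BT}. For a character $\chi\in\hat\pi$ and $\nu\in\Lambda$ write $\chi(\nu)=\chi(\nu(-1))$. Let $o_\alpha\in\hat\pi$ be the orientation character of the root space, so that $o_\alpha(\nu)=(-1)^{m_\alpha\langle\alpha,\nu\rangle}$.

Let $H_\alpha$ be the simply connected cover of the isotropic simple factor of $L_\alpha$. The connected group $H_\alpha(\bR)$ acts transitively on its real flag manifold, a sphere of dimension $m_\alpha+m_{2\alpha}$. If $m_\alpha>1$ the stabilizer is therefore connected, and
\begin{equation}\label{eq:conn}
\chi(\lambda_\alpha)=1\quad\text{for all }\chi\in\hat\pi .
\end{equation}

Our weight group and its bicharacter are
\[
\bX=\Lambda\times\hat\pi\times\bZ,\qquad
R\bigl((\nu,\chi,d),(\nu',\chi',d')\bigr)=(-1)^{dd'}\chi'(\nu).
\]
An $\bX$-graded space is a super vector space through the parity of $d$. Brackets and tensor products of operators follow the Koszul sign rule.

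\subsection{Weight functors}
Put $\cO=\bR[\![t]\!]$ and $\cK=\bR(\!(t)\!)$. The $G(\cO)$-orbits $\Gr^\lambda$ are indexed by the dominant $\lambda\in\Lambda$. Their dimensions $\langle2\rho,\lambda\rangle$ have constant parity on each component \cite[\S3]{N2}. Let $D_n$ be a copy of the part of $D(G)$ supported on the components of parity $n$. Give it the $t$-structure for which a local system on $\Gr^\lambda$ is perverse in degree $n/2-\langle\rho,\lambda\rangle$, and let $\Sat_n$ be the heart. This defines $\Sat\subset\bD$. Convolution $\star$ maps $D_n\times D_{n'}$ to $D_{n+n'}$.

Let $S^\nu=N(\cK)t^\nu$ and $T^\nu=N^-(\cK)t^\nu$. Put
\[
\omega_\nu(A)=H^*_c(S^\nu,A),\qquad \omega=\bigoplus_\nu\omega_\nu .
\]
The space $\omega(A)$ is $\bX$-graded by $\nu$, by the character of $\pi$ and by the cohomological degree $d$. For $A\in D_n$ we call $d-\langle\rho,\nu\rangle-n/2$ the \emph{perverse degree}. For a standard parabolic $Q$ with Levi $L$, the diagram $\Gr\xleftarrow{i}\Gr_Q\xrightarrow{q}\Gr_L$ defines $r_L=q_!i^*$, and $\omega\circ r_L=\omega$. We write $r_\alpha$ when $L=L_\alpha$.

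We use Braden's theorem \cite{Br} on real algebraic sets, as in \cite[\S8]{N2}. Its proof needs only a locally linear action of $\bR_{>0}$.

\begin{lem}\label{l:exact}
The functor $\omega$ is conservative, and $A\in\Sat$ if and only if $\omega(A)$ lies in perverse degree $0$. In particular $\omega$ is exact and faithful on $\Sat$, and $r_L$ is $t$-exact.
\end{lem}
\begin{proof}
The sets $S^\nu\cap\Gr^\lambda$ and $T^\nu\cap\Gr^\lambda$ consist of real points of the corresponding complex varieties. So their dimensions are at most $\langle\rho,\lambda+\nu\rangle$ and $\langle\rho,\lambda-\nu\rangle$ \cite[Theorem 3.2]{MV}. The first bound gives right $t$-exactness. By Braden's theorem $\omega_\nu$ is local cohomology along $T^\nu$, so the second bound gives left $t$-exactness. If $\lambda$ is maximal in the support of $A$, then $S^\lambda$ meets the support in the cell $N(\cO)t^\lambda$. Thus $\omega_\lambda(A)$ is a shift of the stalk at $t^\lambda$, which is nonzero.
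\end{proof}

The group $\pi$ surjects onto the component group of the stabilizer of $t^\lambda$. So an irreducible equivariant local system $\cL$ on $j:\Gr^\lambda\hookrightarrow\Gr$ has rank one. Place it in the degree that makes it perverse for $D_n$. The line $\omega_\lambda(j_!\cL)$ has a weight $y\in\bX$, which determines $(\lambda,\cL,n)$. The set $\bX^+$ of these weights contains every $y$ with $\lambda$ regular dominant. Put
\[
\tD(y)=j_!\cL,\qquad \Delta(y)={}^pH^0j_!\cL,\qquad\nabla(y)={}^pH^0j_*\cL,\qquad\IC(y)=j_{!*}\cL .
\]
Their $\Lambda$-weights lie between $w_0\lambda$ and $\lambda$, and both extreme weight spaces are lines. We write $v_y$ and $v_y^*$ for a top vector and covector. If no weight of $A\in\Sat$ exceeds $\lambda$, then $\Hom(\Delta(y),A)$ is the $y$-weight space of $\omega(A)$. The dual statement holds for $\nabla(y)$.

\subsection{Fusion}
\begin{prop}\label{p:fusion}\mbox{}
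\begin{itemize}
\item[(i)] The functors $\omega$ and $r_L$ are compatibly monoidal. The category $\Sat$ is closed under convolution and is rigid.
\item[(ii)] The filtration of $\omega_\nu(A\star B)$ by the strata $S^\mu\tti S^{\nu-\mu}$ of the convolution space is the filtration of $\omega(A)\otimes\omega(B)$ by the weight $\mu$. Larger $\mu$ give subspaces.
\item[(iii)] There is a natural isomorphism $\beta:A\star B\to B\star A$ such that, for $v,w$ of weights $x,x'$,
\[
\beta(v\otimes w)=R(x,x')\,w\otimes v+\sum w'\otimes v',
\]
where each $v'$ has strictly larger $\Lambda$-weight than $v$.
\item[(iv)] Convolution is itself a monoidal dg functor $\bD\otimes\bD\to\bD$. Its monoidal structure exchanges the middle factors by $\beta^{-1}$.
\end{itemize}
\end{prop}
\begin{proof}
Consider the convolution Grassmannian over $\bR$ that parametrizes a modification at $t=0$ followed by one at $t=x$. Locally on the first factor, the twisted product of $A$ and $B$ is constant in $x$. Its direct image $C$ on the Beilinson--Drinfeld Grassmannian restricts to $A\star B$ at $x=0$ and to $A\boxtimes B$ elsewhere. On either closed half-line, $C$ is the $*$-extension from the open half-line. Let $\psi$ denote nearby cycles from the side on which the first of two points lies to the left. We obtain
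\[
\psi(A\boxtimes B)\simeq A\star B\simeq\psi(B\boxtimes A)\simeq B\star A,
\]
and $\beta$ is the composite of the last two maps.

The sets $S^\nu$ and $\bigsqcup_\mu S^\mu\times S^{\nu-\mu}$ form a family over $\bR$, whose preimage is stratified by the families $S^\mu\tti S^{\nu-\mu}$. Represent the points of $S^\mu$ by $g=t^\mu n$ with $n\in N(\bR[t^{-1}])$ and $n(\infty)=1$. This trivializes each stratum over $\bR$, together with its sheaf. So the fibrewise compactly supported cohomology of $C$ along $S^\nu$ is a filtered local system on $\bR$. Transport from $0$ to $x>0$ gives $\omega(A\star B)\simeq\omega(A)\otimes\omega(B)$ and proves (ii). Associativity follows from the same construction over $x_1\le x_2\le x_3$.

For $x\ne0$ our trivialization differs from the factorization isomorphism by the action of $g\in P(\bR[\![t-x]\!])$ on the second factor. The class of $g$ in $\pi$ is that of $\mu(x)$. Comparing $x>0$ with $x<0$ proves (iii).

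Applying $r_L$ to $C$ over $x\ge0$ gives a specialization map $r_L(A\star B)\to r_LA\star r_LB$. It is compatible with the isomorphisms just constructed, so it is invertible by Lemma \ref{l:exact}. The same lemma shows that $\Sat$ is closed under convolution. On the support of $A$, both projections of the Hecke correspondence are locally trivial with compact fibres. Base change therefore gives left and right duals of $A$ by inversion and Verdier duality, and these operations preserve $\Sat$.

For (iv), sheaves on the Hecke groupoid over $x\geq0$ form a monoidal dg category under convolution; see \cite{HM} for the formalism. Restriction to $x>0$ and restriction to $x=0$ are monoidal. Extension from $x>0$ is a right adjoint, hence lax monoidal, and so is $\psi$. The fibrewise convolution of two complexes of the form $C$ is again a proper direct image of a complex that is locally constant in $x$. Hence it is a $*$-extension, and the lax structure is strong.
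\end{proof}

Duality is exact and negates weights. By the universal properties, it exchanges the objects $\Delta(y)$ with the objects $\nabla(y)$.

\subsection{Standard objects}
The next lemma is a geometric form of the description of intertwining operators between Verma modules by their leading terms, as in \cite{EV}.

\begin{lem}\label{l:key}
Fix $A\in\bD$ and $\nu\in\Lambda$, and let $y=(\lambda,\chi,d)$ be deep. Let $j$ be the inclusion of $\Gr^{\lambda+\nu}$, let $B=\tD(y)\star A$, and let $\varphi:B\to j_*j^*B$ be the adjunction map. Then
\[
\omega_\nu(A)\to\omega_{\lambda+\nu}(j_*j^*B),\qquad w\mapsto\varphi(v_y\otimes w)
\]
is bijective. Up to the twist by $y$, it is induced by an isomorphism of $M(\bR)$-equivariant complexes.
\end{lem}
\begin{proof}
Let $Z$ be the support of $A$. By Proposition \ref{p:fusion}(ii), it suffices to show that the preimage of $N(\cO)t^{\lambda+\nu}$ in $\Gr^\lambda\tti Z$ is the stratum $N(\cO)t^\lambda\tti(S^\nu\cap Z)$. The groups $t^{-\lambda}N(\cO)t^\lambda$ exhaust $N(\cK)$. So $t^\lambda(S^\nu\cap Z)\subset N(\cO)t^{\lambda+\nu}$, which gives one inclusion.

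For the other it is enough to consider the fibre over $t^{\lambda+\nu}$. Its first projection lies in $t^\lambda Z'$, where $Z'$ is a closed finite union of orbits independent of $\lambda$. The set $t^\lambda Z'$ is stable under $S(\bR)$ and loop rotation. Under these groups any point of $\Gr^\lambda\setminus N(\cO)t^\lambda$ degenerates to some $t^{w\lambda}\ne t^\lambda$. For deep $\lambda$ no such point lies in $t^\lambda Z'$.
\end{proof}

By an \emph{operator} we mean a homogeneous natural endomorphism of $\omega$ on the homotopy category of $\bD$, compatible with shifts. Truncation shows that operators of positive perverse degree vanish. It also shows that those of perverse degree $0$ are the natural endomorphisms of $\omega|_\Sat$, acting on perverse cohomology.

\begin{cor}\label{c:local}
Let $u$ be an operator of $\Lambda$-weight $\gamma$. Suppose that $u(v_y\otimes w)=\pm v_y\otimes uw$ for all homogeneous $w$ and for arbitrarily deep $y$. Then $u=0$ in each of the following cases:
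\begin{itemize}
\item[(i)] $\gamma\not\ge0$;
\item[(ii)] $u$ has perverse degree $0$, and $v_y^*\circ u=0$ on $\omega(\nabla(y))$ for all $y$.
\end{itemize}
\end{cor}
\begin{proof}
For $w\in\omega_{\nu-\gamma}(A)$ we have $\varphi(v_y\otimes uw)=\pm u\varphi(v_y\otimes w)$. In case (i), $\lambda+\nu-\gamma$ is not a weight of $j_*j^*B$. In case (ii) we may take $A\in\Sat$. Then $j^*B$ is a perverse local system, so ${}^pH^0j_*j^*B$ is a sum of objects $\nabla(y')$. In both cases the right side vanishes, and Lemma \ref{l:key} gives $uw=0$.
\end{proof}

\begin{lem}\label{l:product}
The tensor product of the lowest covector of $\Delta(y)$ and the top covector of $\Delta(y')$ is nonzero on the image of $\Delta(y+y')\to\Delta(y)\star\Delta(y')$.
\end{lem}
\begin{proof}
Let $\lambda,\lambda'$ be the coweights of $y,y'$ and put $\nu=w_0\lambda+\lambda'$. Then $\omega_\nu(\Delta(y)\star\Delta(y'))$ is the top compactly supported cohomology of the preimage of $S^\nu$ in $\Gr^\lambda\tti\Gr^{\lambda'}$. The map is extension by zero from the open part lying over $\Gr^{\lambda+\lambda'}$. The functional is restriction to the closed cell $\{t^{w_0\lambda}\}\tti N(\cO)t^{\lambda'}$. This cell is dense in a fibre of the first projection, so it meets the open part. In top degree, restriction to a closed subset is surjective, and so is extension from a nonempty open subset of a cell.
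\end{proof}

\begin{lem}\label{l:tree}
Let $\alpha$ be simple and $y=(\lambda,\chi,d)\in\bX^+$. Put $h=\langle\alpha,\lambda\rangle$, $m=m_\alpha$ and $m'=m_{2\alpha}$. On the component of $t^\lambda$, the complex $r_\alpha\tD(y)$ is the object $\tD(y)$ for $L_\alpha$. Its weights are $\lambda-k\ca$ with $0\le k\le h$. For $0<k<h$ the weight space has a basis of two vectors, of perverse degrees
\[
\begin{cases}0\ \text{ and }\ 1-m-m'&\text{if }k\in\bZ,\\
-m/2\ \text{ and }\ 1-m/2-m'&\text{if }k\in\frac12+\bZ\text{ and }m'>0.\end{cases}
\]
\end{lem}
\begin{proof}
The part of $\Gr^\lambda$ over this component is $Q(\cO)t^\lambda$, a bundle of affine spaces over $\Gr^\lambda_{L_\alpha}$. So we may assume $G=L_\alpha$ and use its Bruhat--Tits tree.

If $m'=0$ all links are $m$-spheres, and $\Gr^\lambda$ is the set of geodesics of length $h$ from the base point. If $m'>0$ the links are alternately spheres of dimensions $m+m'$ and $m'$, and the length is $2h$. The geodesics in $S^{\lambda-k\ca}$ run towards the end fixed by $N(\cK)$ for $k$ steps, respectively $2k$ steps, and then turn away. Two directions are excluded at the turning vertex, and one at each later vertex. Thus
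\[
S^{\lambda-k\ca}\cap\Gr^\lambda\simeq(\bR^c\setminus0)\times\bR^l,
\]
with $c=m+m'$ for $k\in\bZ$ and $c=m'$ otherwise. Its dimension is $\langle\rho,2\lambda-k\ca\rangle$ in the first case and smaller by $m/2$ in the second. The local system is trivial on it, because the first edge is fixed. Finally, $H_c^*(\bR^c\setminus0)$ has a basis in degrees $c$ and $1$.
\end{proof}

\section{Quantum supergroups}\label{s:U}
\subsection{Generators and relations}
For a simple root $\alpha$ let $I_\alpha=\{1,2\}$ if $m_\alpha=1$ and $I_\alpha=\{1\}$ otherwise. We regard these sets as disjoint. Attach to their elements the weights
\[
x_1=(\ca,o_\alpha,\langle\rho,\ca\rangle),\qquad x_2=(\ca,1,1).
\]
If $m_\alpha=1$ then $2x_1=2x_2$. Write $\chi_i$ for the character in $x_i$. Define functions of $(\nu,\chi,d)\in\bX$ by
\[
h_\alpha=\langle\alpha,\nu\rangle,\qquad K_i=\chi_i(\nu),\qquad J_i=\chi(\ca),\qquad p_i=\tfrac12(1-K_iJ_i).
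\]
Then $K_i(x_j)=J_j(x_i)$ for all $i,j$, and this number is $1$ if $i,j\in I_\alpha$. If $\alpha$ is even, then $K_1=J_1=1$ by \eqref{eq:conn}.

\begin{defe}\label{d:U}
An object of $\Rep(U)$ is a finite-dimensional $\bX$-graded space with the following endomorphisms.
\begin{itemize}
\item[(i)] For even $\alpha$: elements $E_\alpha,F_\alpha$ of weights $\pm x_1$, with $[E_\alpha,F_\alpha]=h_\alpha$.
\item[(ii)] For odd $\alpha$: elements $E_\alpha,F_\alpha$ of weights $\pm2x_1$ and $e_i,f_i$ of weights $\pm x_i$, $i\in I_\alpha$, with
\begin{gather*}
[e_i,e_j]=[f_i,f_j]=[E_\alpha,e_i]=[F_\alpha,f_i]=0,\qquad[e_i,f_j]=\delta_{ij}K_ip_i,\\
[E_\alpha,f_i]=K_i(1-p_i)e_i,\qquad[F_\alpha,e_i]=K_i(1-p_i)f_i,\\
[E_\alpha,F_\alpha]=\tfrac12h_\alpha+\sum_{i\in I_\alpha}p_i\bigl(\tfrac12-K_ie_if_i\bigr).
\end{gather*}
\end{itemize}
The raising generators $E_\alpha,e_i$ of one simple root are required to supercommute with the lowering generators of every other simple root. On tensor products, $E_\alpha$ and $F_\alpha$ are primitive for even $\alpha$. For odd $\alpha$ the action is
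\begin{align*}
e_i&\mapsto e_i\otimes1+K_i\otimes e_i,&E_\alpha&\mapsto E_\alpha\otimes1+1\otimes E_\alpha+\textstyle\sum_{i\in I_\alpha} K_ie_i\otimes e_i,\\
f_i&\mapsto f_i\otimes J_i+1\otimes f_i,&F_\alpha&\mapsto F_\alpha\otimes1+1\otimes F_\alpha+\textstyle\sum_{i\in I_\alpha} f_i\otimes J_if_i.
\end{align*}
\end{defe}

For one odd pair these are, up to signs, the relations of Lusztig's quantum $\Sl_2$ at $\sqrt{-1}$, with $E_\alpha,F_\alpha$ the second divided powers \cite{Lu}. No Serre relations are imposed.

The tensor product satisfies the relations, by direct expansion. The longest check is the last relation in (ii). There, on both sides, the action on a tensor product exceeds the sum of the actions on the factors by the sum over $i$ of
\[
Kef\otimes p-p\otimes Jef-p\otimes p+(p\otimes1-1\otimes p)(f\otimes e)-\tfrac12(K\otimes K-J\otimes J)(e\otimes f).
\]
For distinct simple roots, take the brackets in the order $[e,f]$, then $[E,f]$ and $[e,F]$, then $[E,F]$. Since $K_i(x_j)=J_j(x_i)$, each is \emph{skew-primitive} once the earlier ones vanish. This means that it acts on tensor products by $u\otimes g+g'\otimes u$, for sign characters $g,g'$ of $\bX$. The antipode is defined recursively, so $\Rep(U)$ is rigid.

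\subsection{Weight modules}
Let $U^+$ and $U^-$ be the algebras generated by the raising and lowering generators, modulo the elements that vanish on all of $\Rep(U)$. Let $U^0$ be the algebra of functions on $\bX$ generated by sign characters and linear functions. The relations give $U=U^-U^0U^+$.

Suppose that $v$ is killed by the raising generators and that a covector $\xi$ kills the images of the lowering generators. For homogeneous $u^\pm\in U^\pm$ we have
\begin{equation}\label{eq:top}
u^+(v\otimes w)=\pm v\otimes u^+w,\qquad(\xi\otimes\eta)\circ u^-=\pm\xi\otimes(\eta\circ u^-).
\end{equation}
The same holds with the factors exchanged, and the signs depend only on weights.

\begin{lem}\label{l:sl2}
The $\Lambda$-character of any object of $\Rep(U)$ is $W$-invariant. A weight vector $v\neq0$ killed by the raising generators of $\alpha$ has $h_\alpha\ge0$. If $\alpha$ is even, or if $p_i=1$ on $v$ for all $i\in I_\alpha$, then $v$ generates a module of dimension at least $h_\alpha+1$ when $m_\alpha>1$, and at least $2h_\alpha$ when $m_\alpha=1$.
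\end{lem}
\begin{proof}
For even $\alpha$ this is $\Sl_2$-theory. Let $\alpha$ be odd and fix the values of $K_i,J_i$, $i\in I_\alpha$. The pairs $e_i,f_i$ with $p_i=1$ generate a Clifford algebra. It commutes with $E_\alpha,F_\alpha$, which generate a copy of $\Sl_2$. On the common kernel of these $e_i$ we have $[E_\alpha,F_\alpha]=\frac12(h_\alpha-\sum p_i)$. So the space is the tensor product of a spin module and an $\Sl_2$-module, and the claims follow.
\end{proof}

\subsection{The classical quotient}\label{ss:Z}
Let $\bX_0$ be the group of weights $(\nu,1,d)$ with $\chi(\nu)=1$ for all $\chi\in\hat\pi$. On $\bX_0$ we have $K_i=J_i=1$. Let $\cZ\subset\Rep(U)$ consist of the modules with weights in $\bX_0$ on which all $e_i,f_i$ vanish.

Let $\vartheta_\alpha$ be the $\Lambda$-weight of $E_\alpha$. On objects of $\cZ$ the $E_\alpha,F_\alpha$ satisfy the Chevalley relations of a root system with simple roots $\vartheta_\alpha$, and the Serre relations follow from finite dimensionality. So $\cZ$ is semisimple. It is the category of $\bZ$-graded representations of a connected reductive group $\check H$.

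\section{The abelian equivalence}\label{s:ab}
We write $\cH$ and $\cH_U$ for the Hopf superalgebras of matrix coefficients of $\Sat$ and $\Rep(U)$. The two categories are their categories of finite-dimensional comodules.

\subsection{Rank one}
\begin{prop}\label{p:rank1}
Suppose $G=L_\alpha$. Then $\omega$ lifts to a monoidal functor $\Sat\to\Rep(U)$. Each $\omega(\Delta(y))$ is generated under $U^+$ by its lowest weight space.
\end{prop}
\begin{proof}
In Steps 1--4 we assume that $G=\GL_2$ if $m_\alpha=1$, and that $G$ is simple and adjoint otherwise.

\emph{Step 1: generators.} For $i\in I_\alpha$ there is a simple object $V_i$ on an orbit with $h_\alpha=1$, with a basis $v_+,v_-$ of weights $y_i,y_i-x_i$. For $V_1$ take constant coefficients, and for $V_2$ take the sign local system of the tautological bundle on $\bR\bP^1$. We arrange that $2y_1=2y_2$. The weights $z\in\bX^+$ with $h_\alpha(z)=0$ give invertible objects $\one_z$. Every $y\in\bX^+$ has the form $z+\sum n_iy_i$ with $n_i\geq 0$.

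Let the generators act on $\one_z$ by zero. If $\alpha$ is even, let $V_1$ be the standard module. If $\alpha$ is odd, then $p_j=\delta_{ij}$ on $V_i$. In that case put $e_iv_-=v_+$ and $f_iv_+=K_iv_-$, and let the other generators act by zero. We check that three kinds of structure in $\Sat$ are $U$-linear.

(a) On $\one_z\star V_i$ and on $V_1\star V_2$ the weights are distinct, so $\beta(v\otimes w)=R(x,x')w\otimes v$ exactly. This map is $U$-linear, since $K_j=J_j$ on any factor where $e_j$ acts by zero.

(b) Write $y=y_i$ and $x=x_i$. Let $Y_i\subset V_i\star V_i$ be the image of $\Delta(2y)$. On it $\beta$ is the scalar $R(y,y)$, and its middle weight space is nonzero by Lemma \ref{l:product}. For some scalar $c$,
\[
\beta(v_+\otimes v_-)=R(y,y-x)\,v_-\otimes v_+,\qquad
\beta(v_-\otimes v_+)=R(y-x,y)\,v_+\otimes v_-+c\,v_-\otimes v_+ .
\]
Hence $Y_i$ has dimension three, and its middle weight space is spanned by
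\[
v_+\otimes v_-+R(x,y)\,v_-\otimes v_+ .
\]
The image $Y_i'$ of $\beta-R(y,y)$ is spanned by $v_+\otimes v_--R(y,x)\,v_-\otimes v_+$. We have $R(x,y)R(y,x)=R(x,x)=(-1)^{m_\alpha}$. The coproduct formulas now show that $Y_i$ and $Y_i'$ are $U$-submodules.

(c) If $\alpha$ is odd then $Y_i'\subset Y_i$, and $Y_i/Y_i'=\IC(2y_i)$. As a $U$-module this is the standard module for $E_\alpha,F_\alpha$. If $m_\alpha=1$, rescale $v_-\in V_2$ so that the isomorphism $Y_1/Y_1'\simeq Y_2/Y_2'$ in $\Sat$ is $U$-linear.

\emph{Step 2: the action.} Let $\sfz$ be the matrix coefficient of $\one_z$. Let $\left(\begin{smallmatrix}\sfa_i&\sfb_i\\\sfc_i&\sfd_i\end{smallmatrix}\right)$ be those of $V_i$, with $\sfb_i$ pairing $v_-$ with $v_+^*$. By (a)--(c), the same relations of the following form hold in $\cH$ and in $\cH_U$:
\begin{itemize}
\item any two generators commute up to sign, except $\sfa_i$ and $\sfd_i$;
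\item $\sfa_i\sfd_i=\pm\sfz\pm\sfb_i\sfc_i$, where $z=2y_i-x_i$;
\item $\sfa_2^2=\pm\sfa_1^2$, $\sfb_2^2=\pm\sfb_1^2$ and $\sfc_2^2=\pm\sfc_1^2$ if $m_\alpha=1$.
\end{itemize}
So any polynomial in the generators, after left multiplication by a monomial in the $\sfa_i$, reduces to a combination of monomials $\sfz\sfa^n\sfc^k\sfb^l$. Here $n,k,l$ are multi-indices with $n_2,k_2,l_2\le1$.

These monomials are linearly independent in $\cH$. Each is a coefficient of a tensor product with highest weight $y=z+\sum(n_i+k_i+l_i)y_i$. The part of its coproduct that passes through the weight $y$ is
\[
\pm\,\sfz\sfa^{n+l}\sfc^k\otimes\sfz\sfa^{n+k}\sfb^l .
\]
This is nonzero by Lemma \ref{l:product} and its dual. Its weights determine $k$ and $l$, and then $y$ determines $n$ and $z$. Taking $y$ maximal in a linear relation proves independence.

Multiplication by $\sfa_i$ is injective on $\cH_U$, by \eqref{eq:top} and $U=U^-U^0U^+$. So every relation among the generators in $\cH$ holds in $\cH_U$. This gives a bialgebra map to $\cH_U$ from the subalgebra they generate. Equivalently, it gives a monoidal functor $\Sat'\to\Rep(U)$, where $\Sat'$ consists of the subquotients of sums of tensor products of the $V_i$ and $\one_z$.

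\emph{Step 3: $\Sat'=\Sat$.} All simple objects lie in $\Sat'$. Consider the weights $y$ with all $p_i(y)=1$, or all $y$ if $\alpha$ is even. They index a union of blocks, because the $p_i$ are determined by the component and by the action of the central element $\ca(-1)$. For such $y$, Lemmas \ref{l:tree} and \ref{l:sl2} give $\dim\omega(\IC(y))\ge\dim\omega(\Delta(y))$. So $\Delta(y)=\IC(y)$, and dually $\IC(y)=\nabla(y)$. These blocks are therefore semisimple, and the product $V$ of the $V_i$ is projective.

By rigidity $V\star A$ is projective for every $A$. So it is the sum of the objects $V\star A'$ over the composition factors $A'$ of $A$, and it lies in $\Sat'$. Finally, $A$ is a quotient of $V^\vee\star V\star A$.

\emph{Step 4: generation.} The monomials $\sfz\sfa^n\sfb^l$ of highest weight $y$ are coefficients of $\nabla(y)$ against $v_y^*$. By Lemma \ref{l:tree} they correspond to a basis of $\omega(\nabla(y))$ with distinct weights. Each is nonzero on $U^+$. This is clear for even $\alpha$. For odd $\alpha$ and $l_1=2r+\epsilon$ with $\epsilon\in\{0,1\}$, it is nonzero on $E_\alpha^re_1^\epsilon e_2^{l_2}$, by (c) and \eqref{eq:top}. So only the top line of $\omega(\nabla(y))$ is killed by all raising generators. The claim for $\Delta(y)$ is dual.

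\emph{Step 5: general $G$.} Put $H=H_\alpha$, let $\bar H$ be its adjoint group, and let $H'$ be the group treated above. The maps from $\Gr_G$ and $\Gr_{H'}$ to $\Gr_{\bar H}$ are homeomorphisms on components. They commute with $\omega$ and with fusion. The isomorphism $\omega\psi(A\boxtimes B)\simeq\omega(A)\otimes\omega(B)$ depends only on the underlying complexes.

Every $H(\cO)$-equivariant perverse sheaf on $\Gr_{\bar H}$ is equivariant for the identity component of $H'(\cO)$. For $\GL_2$ this is clear. Otherwise the stabilizers in $H(\cO)$ are connected, so the finite centre of $H(\bR)$ acts trivially. By induction from the identity component, the sheaf is a direct summand of one that comes from $\Sat(H')$.

A morphism between the underlying sheaves of $A,B\in\Sat(H')$ is a sum of equivariant morphisms $A\to B\star\one_z$, so it commutes with the generators. Hence the generators act naturally on all these summands, and thus on $\Sat(G)$, with the same relations and coproduct. The functions $h_\alpha,K_i,J_i$ are intrinsic to the $H(\cO)$-equivariant sheaf. The weights of the generators are correct, because an element of $M(\bR)$ acts on $\Gr_{\bar H}$ as an element of the minimal Levi of $H'(\bR)$ does. Finally, the underlying sheaf of $\Delta(y)$ is that of a standard object for $H'$.
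\end{proof}

\subsection{Higher rank}
For general $G$, the functors $r_\alpha$ and Proposition \ref{p:rank1} make each generator an operator with the right coproduct. Take the brackets between raising and lowering generators of distinct simple roots, in the order given after Definition \ref{d:U}. Each in turn is skew-primitive, and its weight is neither $\le0$ nor $\ge0$. So it kills every $v_y$, and it vanishes by Corollary \ref{c:local}(i). We obtain a monoidal functor $\omega:\Sat\to\Rep(U)$.

\begin{lem}\label{l:gen}
Each $\omega(\Delta(y))$ is generated under $U^+$ by its lowest weight space.
\end{lem}
\begin{proof}
Let $\phi\ne0$ be a functional on $\omega_\nu(\Delta(y))$ that kills the images of all raising generators. We must show $\nu=w_0\lambda$. The functional is a Borel--Moore cycle on $S^\nu\cap\Gr^\lambda$, whose support $Z$ has the maximal dimension $\langle\rho,\lambda+\nu\rangle$.

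Fix $\alpha$. Let $j:\Gr^\kappa_{L_\alpha}\hookrightarrow\Gr_{L_\alpha}$ be the largest orbit that meets $q(Z)$, and let $B$ be the restriction of $r_\alpha\tD(y)$ to its closure. Then $\phi$ factors through the quotient ${}^pH^0B$ of $r_\alpha\Delta(y)$. Its pullback to ${}^pH^0j_!j^*B$ is nonzero, being the restriction of a top-dimensional cycle to an open set that meets its support. This object is a sum of standard objects for $L_\alpha$. By Proposition \ref{p:rank1}, $\nu$ is their lowest weight. Hence $q(Z)=\{t^\nu\}$.

The Zariski closure of $Z$ contains a Mirkovi\'c--Vilonen cycle of weight $\nu$ for $G_\bC$. Every simple root of $G_\bC$ belongs to some $L_\alpha$; if $\Sigma$ is empty there is nothing to prove. So this cycle projects to a point in the Grassmannian of every standard Levi of $G_\bC$ of semisimple rank one. By \cite{BG}, the cycles form the crystal of the irreducible representation of highest weight $\lambda$, and its restriction to a Levi is computed by this projection. Our cycle is thus killed by all lowering crystal operators, and $\nu=w_0\lambda$.
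\end{proof}

\begin{prop}\label{p:ff}
The functor $\omega:\Sat\to\Rep(U)$ is fully faithful, and its image is closed under subquotients.
\end{prop}
\begin{proof}
By Lemma \ref{l:gen}, $\omega(\Delta(y))$ has a unique maximal submodule. Dually, every nonzero submodule of $\omega(\nabla(y))$ contains $v_y$. A nonzero submodule of $\omega(\IC(y))$ thus contains the top line, and hence the lowest line by Lemma \ref{l:sl2}. So the modules $\omega(\IC(y))$ are simple, and they are pairwise distinct.

A nonsplit extension of two simple objects is a quotient of some $\Delta(y)$ or a subobject of some $\nabla(y)$. It therefore stays nonsplit. It follows that $\omega$ preserves socles. By induction on length it is bijective on subobjects. Applying this to graphs shows that it is full.
\end{proof}

\begin{lem}\label{l:free}
Fix a weight. For deep $y$, the map $u\mapsto uv_y\in\omega(\Delta(y))$ is injective on that weight space of $U^-$. Likewise $u\mapsto v_y^*\circ u\in\omega(\nabla(y))^*$ is injective on that weight space of $U^+$.
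\end{lem}
\begin{proof}
The maps $\Delta(y+y')\to\Delta(y)\star\Delta(y')$ and their duals show, by \eqref{eq:top}, that the kernels decrease with $y$. So we must show that a homogeneous $u$ lying in all the kernels is zero. We use induction on height, for both signs together, where simple coroots have height one. In height one the relevant weight spaces have dimension $|I_\alpha|$, by Lemmas \ref{l:tree} and \ref{l:sl2}. They are spanned by the images of the $|I_\alpha|$ generators, by Lemma \ref{l:gen} and Proposition \ref{p:ff}.

Now let $u\in U^-$ have $\Lambda$-weight $\gamma$ and height at least two; the case of $U^+$ is symmetric. Since $u$ kills $v_y\otimes v_{y'}$, the intermediate terms of its coproduct vanish by induction. So $u$ is skew-primitive, and it vanishes on $\Sat$ by Corollary \ref{c:local}.

Write the bracket of $u$ with a raising generator as $\sum u_k^-\phi_{kl}u_l^+$ with $\phi_{kl}\in U^0$. Here the $u_k^-$ are independent of smaller height, and the $u_l^+$ are independent of height at most one. On $\Delta(y)\star\nabla(y')$, formula \eqref{eq:top} gives
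\begin{equation}\label{eq:cell}
\langle\xi\otimes v_{y'}^*,\,u^-\phi u^+(v_y\otimes w)\rangle
=\pm\langle\xi,u^-v_y\rangle\,\phi(y+y')\,\langle v_{y'}^*,u^+w\rangle .
\end{equation}
The bracket vanishes on $\Sat$. By induction each $\phi_{kl}$ vanishes on all deep weights, so it is zero.

Thus $u$ supercommutes with all raising generators. If $u\neq0$ on $Y\in\Rep(U)$, it gives a nonzero $U^+$-linear map $Y\otimes\bC u\to Y$. By rigidity we get a vector of weight $\gamma$ in $Y^\vee\otimes Y$ killed by all raising generators. Then $\gamma$ is dominant by Lemma \ref{l:sl2}, which contradicts $\gamma<0$.
\end{proof}

\begin{thm}\label{t:abelian}
The functor $\omega:\Sat\to\Rep(U)$ is an equivalence of monoidal categories. It identifies $\Sat_n$ with the modules whose weights satisfy $2d-\langle2\rho,\nu\rangle=n$.
\end{thm}
\begin{proof}
By Proposition \ref{p:ff} we have $\cH\subset\cH_U$. Let $Y\in\Rep(U)$ and let $y$ be deep. Consider a coefficient of $\IC(y)\otimes Y$ between $v_y\otimes Y$ and $v_y^*\otimes Y^*$. By \eqref{eq:top} it is a finite sum of functions
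\[
u^-\phi u^+\mapsto g^-(u^-)\,\phi(y+x)\,g^+(u^+),
\]
where $x$ is a weight of $Y$ and the $g^\pm$ are homogeneous functionals of height bounded in terms of $Y$. By Lemma \ref{l:free} and \eqref{eq:cell}, it lies in $\cH$.

The subspace $v_y\otimes Y$ generates $\IC(y)\otimes Y$. Indeed, a map to $Y'$ that kills it corresponds to a map $\IC(y)\to Y'\otimes Y^\vee$ that kills $v_y$. Similarly $v_y^*\otimes Y^*$ generates the dual. So all coefficients of $\IC(y)\otimes Y$ lie in $\cH$, and this module comes from $\Sat$. The same then holds for the quotient $Y$ of $\IC(y)^\vee\otimes\IC(y)\otimes Y$.
\end{proof}

\section{The derived equivalence}\label{s:der}
From now on we identify $\Sat$ with $\Rep(U)$.

\subsection{The Ext algebra and its Koszul dual}
The inclusion of the heart extends to a monoidal dg functor $D^b(\Sat)\to\bD$. After ind-completion it has a continuous conservative right adjoint, which is $\Sat$-linear by rigidity. Let $\cA$ be the image of the unit $\one$ under this adjoint. By the Barr--Beck theorem \cite[\S4.7]{HA}, $\cA$ is an algebra, and $\bD$ is the thick subcategory of right $\cA$-modules generated by the $Y\otimes\cA$.

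The realization functor is bijective on $\Hom$ and $\Ext^1$ and injective on $\Ext^2$. So $\cA$ is coconnective, and its cohomology objects $\cA^q\in\Ind\Rep(U)$ satisfy $\cA^0=\one$ and $\cA^1=0$. There is a spectral sequence
\begin{equation}\label{eq:ss}
\Ext^p_U(Y,\cA^q)\Longrightarrow\Ext^{p+q}_\bD(Y,\one).
\end{equation}
The underlying dg algebra of $\cA$ is simply connected for the perverse grading, so it has a graded augmentation. The functor $-\otimes_\cA\bC$ is $t$-exact and extends $\omega|_\Sat$, so its cohomology is $\omega$. Put $\cW=\mathrm{Tor}^\cA(\bC,\bC)$.

Call an operator $u$ \emph{primitive} if it has negative perverse degree and acts on $\omega(A\star B)$ by $u\otimes1+1\otimes u$ for all $A,B\in\bD$.

\begin{lem}\label{l:hopf}
The coalgebra $\cW$ is a connected graded commutative Hopf superalgebra. Its indecomposables form a locally finite $U$-module with weights in $\bX_0$. Their dual is the space of primitive operators.
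\end{lem}
\begin{proof}
Let $\cH^\bullet$ be the bialgebra of matrix coefficients of $\omega$ on the homotopy category of $\bD$. Its graded dual is the algebra of operators. It is nonnegatively graded, with $\cH^0=\cH$. By \cite{R}, $\cH^\bullet=\cH\otimes\cW'$, where the subalgebra $\cW'$ of coinvariants is an algebra in $\cH$-comodules.

Let $\omega^R$ be the right adjoint of $-\otimes_\cA\bC$ on $\Ind\bD$. Writing $\omega^R(\bC)$ as a filtered colimit of objects of $\bD$ gives $\omega\omega^R(\bC)=\cH^\bullet$. On the other hand, $\omega^R(\bC)$ is coinduced from the nonequivariant $\cA$-module $\bC$, and that module is recovered by applying $\bC\otimes_\cH-$. Since $\cH^\bullet$ is free over $\cH$, we obtain $\cW=\bC\otimes_\cH\cH^\bullet$ as a quotient coalgebra. Thus $\cW^*$ consists of the operators $u$ that act by $1\otimes u$ on $\omega(A\star B)$ whenever $A\in\Sat$.

Let such a $u$ have $\Lambda$-weight $\gamma$ and character $\chi_u$. Its action on $\omega(B\star A)$ is the conjugate of $1\otimes u$ by $\beta_{A,B}$, and also by $\beta_{B,A}^{-1}$. By Proposition \ref{p:fusion}(iii), the first conjugate does not lower the weight of the $A$-factor and the second does not raise it. So both equal their diagonal parts. On a weight $(\nu,\chi,d)$ of $A$ these are $\chi_u(\nu)\,u\otimes1$ and $\chi(\gamma)\,u\otimes1$. Since they agree for all weights, both signs are always $1$.

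Hence the weight of $u$ lies in $\bX_0$, and $u$ acts on $\omega(B\star A)$ by $u\otimes1$. So $\cW$ is a quotient bialgebra of $\cH^\bullet$, isomorphic to $\cW'$ as an algebra.

Write $\beta=\mathrm{flip}\circ\tau$. We have shown that $\tau$ commutes with $1\otimes u$ and with $u\otimes1$ when the other factor is perverse. Since $\tau$ depends only on perverse cohomology, it commutes with them in general. Naturality of $u$ with respect to $\beta$ now shows that its coproduct is invariant under the flip.
\end{proof}

\subsection{Primitive operators}
Let $p(\gamma,k)$ be the dimension of the space of primitive operators of $\Lambda$-weight $\gamma$ and perverse degree $-k$. It is $W$-invariant by Lemmas \ref{l:hopf} and \ref{l:sl2}.

Since $M(\bR)=S(\bR)M(\bR)^0$, the ring $H^*(BM(\bR))=H^*(BM(\bR)^0)$ is polynomial. The exterior algebra $H_*(M(\bR)^0)$ acts on $\omega$ through $r_M$.

\begin{lem}\label{l:zero}
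The primitive operators of $\Lambda$-weight $0$ are the primitive elements of $H_*(M(\bR)^0)$. In particular $p(0,k)=0$ for even $k$.
\end{lem}
\begin{proof}
Equivariant complexes on a regular orbit $\Gr^\lambda$ are the same as $M(\bR)$-equivariant complexes on a point. On their $*$-extensions, $\omega_\lambda$ is the forgetful functor up to a twist. So $H_*(M(\bR)^0)$ acts faithfully. By Yoneda's lemma, an operator $u$ of weight $0$ acts on these top weight spaces by an element of $H_*(M(\bR)^0)$, which might depend on $(\lambda,\chi,n)$.

If $u$ is primitive it kills $v_y$. By Lemma \ref{l:key} it then acts on any weight space of any $\omega(A)$ by the element attached to each sufficiently deep weight. So this element is independent of the weight. It is primitive because $r_M$ is monoidal and the action is faithful.
\end{proof}

Let $\gamma$ be a negative multiple of a simple coroot $\ca$, and let $k>0$. Write $t(\gamma,k)$ for the dimension of the part of $\omega_{\lambda+\gamma}(\tD(y))$ in perverse degree $-k$, for deep $y$. It is given by Lemma \ref{l:tree}.

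\begin{lem}\label{l:bound}
Every nonzero $\Lambda$-weight of a primitive operator is conjugate under $W$ to a negative multiple $\gamma$ of a simple coroot $\ca$. For such $\gamma$,
\begin{equation}\label{eq:bound}
p(\gamma,k)\le t(\gamma,k),\qquad p(\gamma,k)+p(\gamma-\vartheta_\alpha,k)\le t(\gamma-\vartheta_\alpha,k),
\end{equation}
and $p(\gamma,k)=0$ unless $\gamma\in-\lambda_\alpha-\bZ_{\ge0}\vartheta_\alpha$. The primitive operators span a finite-dimensional, purely odd space.
\end{lem}
\begin{proof}
By Corollary \ref{c:local}(i), each weight is $\ge0$ or $\le0$. Among the positive conjugates of a nonzero weight choose one of least height. Some simple reflection lowers its height, and so makes it negative. This forces it to be a multiple of that simple coroot.

The same corollary shows that a nonzero primitive $u$ of negative weight has $uv_y\ne0$ for all deep $y$. This gives the first inequality. For the second, let $u,u'$ be primitive of weights $\gamma,\gamma-\vartheta_\alpha$, and suppose $(F_\alpha u+u')v_{2y}=0$. Apply the map $\tD(2y)\to\tD(y)\star\tD(y)$. The component whose first factor has weight $\lambda-\vartheta_\alpha$ and perverse degree $0$ is $\pm F_\alpha v_y\otimes uv_y$. So $u=0$, and then $u'=0$.

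By $\Sl_2$-theory, $p(\gamma-\vartheta_\alpha,k)\le p(\gamma,k)$, also for $\gamma=0$. The entries of Lemma \ref{l:tree} outside $-\lambda_\alpha-\bZ_{\geq0}\vartheta_\alpha$ have $\gamma\in\bZ\vartheta_\alpha$ and $k$ even. They are excluded by Lemma \ref{l:zero}. For each remaining entry, the cohomological degree $\langle\rho,\gamma\rangle-k$ is odd. This parity is $W$-invariant on $\bX_0$, since $\langle\rho,\vartheta_\alpha\rangle$ is even.

Finally, every simple constituent of the module in Lemma \ref{l:hopf} has $0$ or some $\pm\lambda_\alpha$ as a weight. These weight spaces are finite-dimensional.
\end{proof}

Let $\fv=\cA^{>0}/(\cA^{>0})^2$ be the indecomposables of the cohomology algebra $\cA^\bullet$.

\begin{cor}\label{c:poly}
The algebra $\cA^\bullet$ belongs to $\Ind\cZ$ and has the graded character of the polynomial algebra on $\fv$. The space $\fv^{k+1}$ is dual to the primitive operators of perverse degree $-k$. The pairing of $u$ with the coefficients of $\xi:Y\to Y'[k+1]$ is the action of $u$ on the cone of $\xi$.
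\end{cor}
\begin{proof}
By Lemmas \ref{l:hopf} and \ref{l:bound} and the Milnor--Moore theorem \cite{MM}, $\cW^*$ is the exterior algebra on the primitive operators. The cobar spectral sequence $\mathrm{Cotor}^\cW(\bC,\bC)\Rightarrow\cA^\bullet$ converges, since $\cA$ is simply connected. It starts from a polynomial algebra in even total degree, so it degenerates. Its edge map is the stated pairing. Within each $\cA^q$ the parity of $d$ is constant, so the odd generators of $U$ act by zero.
\end{proof}

\begin{prop}\label{p:char}
We have $p(-\lambda_\alpha,k)=t(-\lambda_\alpha,k)$, and the primitive operators of this weight come from $L_\alpha$. The character of $\fv$ is \eqref{eq:v}.
\end{prop}
\begin{proof}
If $m_\alpha=1$, both sides vanish. Let $m=m_\alpha>1$ and $m'=m_{2\alpha}$. Assume first that $G=L_\alpha$ and that equality fails.

If $m'=0$, then $\fv$ is a trivial module. Moreover $\Ext_U^{>0}(\one,\one)=0$. For even $m$ this holds by semisimplicity. For odd $m$ the block of $\one$ consists of modules over $\Sl_2$ and the exterior algebra on $e_1,f_1$, so $\Ext_U^p(\one,\one)\subset(\Sym^p\bC^2)^{\Sl_2}$. By \eqref{eq:ss} and Lemma \ref{l:zero}, $\Ext^*_\bD(\one,\one)=H^*(BG(\bR))$ has the Poincar\'e series of $H^*(BM(\bR))$. But $BM(\bR)\to BG(\bR)$ is an $m$-sphere bundle. For even $m$ it is orientable, and the series differ by the factor $1+s^m$. For odd $m$ the maximal compact subgroups have different ranks. This is a contradiction.

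If $m'>0$, then $\Rep(U)$ is semisimple, and $\fv$ has at most one nontrivial constituent, of even dimension. For $m'>1$ it is two-dimensional by \eqref{eq:bound}, so it has no nonconstant invariants. For $m'=1$ it lies in degree $m/2+1$ and has no linear or quadratic invariants. In either case $H^{m+m'+1}(BG(\bR))$ and $H^{m+m'+1}(BM(\bR))$ have the same dimension. This contradicts the Gysin sequence of an oriented bundle of spheres of odd dimension $m+m'$, since both spaces have even cohomology.

For general $G$, primitive operators pull back along $r_\alpha$. Those of weight $-\lambda_\alpha$ remain nonzero on $v_y$, by Lemma \ref{l:tree}. This gives the equality. Now \eqref{eq:bound} gives $p(-\lambda_\alpha-\vartheta_\alpha,k)=0$, so no further multiples occur. Together with Lemma \ref{l:zero} and $W$-invariance, this yields \eqref{eq:v}.
\end{proof}

\subsection{Lifting the generators}
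When $\Rep(U)$ is not semisimple, the classes in $\fv$ could support differentials in \eqref{eq:ss}. We show that they do not.

Let $\Psi$ be Nadler's specialization functor from the equivariant derived category of the affine Grassmannian of $G_\bC$ to $D_0$ \cite[\S5]{N2}. It is the nearby cycles functor for modifications at $t=\pm\sqrt{-1}\,x$ as $x\to0^+$.

\begin{lem}\label{l:spec}
Let $\IC_\lambda$ be a simple equivariant perverse sheaf on the affine Grassmannian of $G_\bC$. Then $\Psi(\IC_\lambda)$ is a direct sum of shifts of objects of $\cZ$.
\end{lem}
\begin{proof}
The functor $r_M$ commutes with restriction to $x=0$. By Braden's theorem it also commutes with $*$-extension from $x>0$; compare \cite[\S8]{N2}. Hence $\omega_\nu\Psi(\IC_\lambda)$ is, $M(\bR)$-equivariantly, the cohomology of $r_{M_\bC}\IC_\lambda$ on the components of $\Gr_{M_\bC}$ whose coweights $\mu$ satisfy $\mu+\bar\mu=\nu$. There this complex is a semisimple perverse sheaf placed in degree $\langle\rho,\nu\rangle$.

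The Chern class of an equivariant ample line bundle satisfies hard Lefschetz on these groups. So it does on the perverse cohomology of $\Psi(\IC_\lambda)$, and this complex splits by Deligne's criterion \cite{D}.

The group $\pi$ acts through the connected group $M(\bC)$, and $\nu(-1)$ is a norm from a complex torus. So all weights lie in $\bX_0$. All cohomological degrees have the parity of $\dim\Gr_{G_\bC}^\lambda$, so the odd generators act by zero.
\end{proof}

\begin{prop}\label{p:lift}
The natural map $\bigoplus_Y Y\otimes\Ext^{>0}_\bD(Y,\one)\to\fv$ is surjective, where $Y$ runs over the simple objects of $\cZ$.
\end{prop}
\begin{proof}
The cokernel is a quotient module of $\fv$. By Corollary \ref{c:poly}, its dual consists of the primitive operators that vanish on the cones of all morphisms $Y\to Y'[k]$ with $Y,Y'\in\cZ$.

\emph{Weight zero.} Take $\lambda\in\Lambda$ regular dominant, so that its centralizer in $G_\bC$ is $M_\bC$. Since $\IC_\lambda$ is a parity complex, restriction to the open orbit gives a surjection $\Ext^*(\IC_\lambda,\IC_\lambda)\to H^*(BM(\bC))$ \cite[Corollary 2.9]{JMW}. The latter ring surjects onto $H^*(BM(\bR))$, because $M$ is anisotropic modulo its centre.

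So every element of $H^*(BM(\bR))$ is induced, on the line $\omega_{2\lambda}\Psi(\IC_\lambda)$, by a graded endomorphism of $\Psi(\IC_\lambda)$. By Lemma \ref{l:spec} it is induced by a graded endomorphism of an object of $\cZ$. By Lemma \ref{l:zero}, the cokernel has no zero weight.

It remains to treat the weights $\pm\lambda_\alpha$ where $2\alpha\in\Sigma$, or where $m_\alpha>1$ is odd.

\emph{Simple adjoint groups.} If $2\alpha\in\Sigma$, all simple roots are even. Indeed, apply \eqref{eq:conn} to the orientation character of the simple root adjacent to $\alpha$; the other simple roots are conjugate to that one. So $\Rep(U)$ is semisimple and \eqref{eq:ss} degenerates.

Let $m_\alpha>1$ be odd, and let $\varpi$ be the fundamental coweight dual to $\alpha$. For $\nu$ in the coroot lattice let $n(\nu)$ be the coefficient of $\ca$, and put
\[
\varepsilon(\nu,\chi,d)=(-1)^{n(\nu)}\chi(\varpi).
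\]
This character is trivial on the weights of all generators of $U$. So all Ext groups vanish between modules on which it takes different values. It equals $-1$ on the constituent $Y$ of $\fv$ that contains the weight $\ca$, and $Y$ lies in degree $m_\alpha$. Every other constituent contains the weight $0$ or another simple coroot, so it has $\varepsilon=1$. Thus $\varepsilon=1$ on $\cA^q$ for $q<m_\alpha$, and all differentials from $\Hom(Y,\cA^{m_\alpha})$ vanish.

\emph{General groups.} Let $G_1$ be the simple adjoint factor containing $\alpha$. The neutral component of $\Gr$ is the product of those of the simple factors. This gives a monoidal functor $\iota$ from complexes on the neutral component of $\Gr_{G_1}$ to $\bD$, commuting with $\omega$.

Let $u\ne0$ be primitive of weight $-\lambda_\alpha$. It comes from $L_\alpha$, so it is nonzero on $v_y\in\omega(\iota\tD(y))$ for $y$ deep for $G_1$. The proof of the first bound in \eqref{eq:bound} applies to the neutral component alone. By Proposition \ref{p:char}, $\iota^*u$ is therefore the restriction of a nonzero primitive operator for $G_1$. That operator is nonzero on the cone of some $\xi:Y\to\one[k]$, with $Y$ a constituent of the module $\fv$ for $G_1$. Then $u$ is nonzero on the cone of $\iota(\xi)$. Finally $\iota(Y)\in\cZ$, by \eqref{eq:conn} and parity.
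\end{proof}

\subsection{Formality}
The last step is a form of the principle that deformations of a unit object form a group, and so are unobstructed in characteristic zero.

\begin{thm}\label{t:derived}
There is an isomorphism $\Sym\fv\simeq\cA$ of algebras in $\Ind D^b(\Sat)$. Consequently $\bD\simeq\Perf_U(\Sym\fv)$ as module categories over $\Rep(U)$.
\end{thm}
\begin{proof}
On $\cZ$ the isomorphism $\beta$ is the super flip. Indeed, let $Y,Y'\in\cZ$ with $Y=\IC(y)$ simple. Both maps are $U$-linear on $Y\otimes Y'$, and they agree on the generating subspace $v_y\otimes Y'$.

Let $\cB$ be the image of $\cA$ under the right adjoint of $\Ind D^b(\cZ)\to\Ind D^b(\Sat)$. It is a dg algebra in $\Ind\cZ$ with an algebra map $\cB\to\cA$, and $H^*(\cB)=\bigoplus_YY\otimes\Ext^*_\bD(Y,\one)$. The monoidal functor of Proposition \ref{p:fusion}(iv) restricts on $\cZ\times\cZ$ to the tensor product with its usual monoidal structure. No higher coherences enter here, because $\cZ$ lies in the heart. So we get a morphism of $A_\infty$-algebras
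\[
\mu:\cB\otimes\cB\to\cB,
\]
which on cohomology is the identity on each factor.

By Proposition \ref{p:lift} choose a map $x:\fv\to H^*(\cB)$ lifting the identity of $\fv$. Let $\fm$ be the augmentation ideal of the exterior algebra Koszul dual to $\Sym\fv$. It is nilpotent and supercommutative. An algebra map $\Sym\fv\to\cB$ inducing $x$ is given by an invariant Maurer--Cartan element of $\fm\otimes\cB$ whose linear term represents $x$.

Suppose that $\xi$ is such an element modulo $\fm^k$, where $k\ge2$. Let $o$ be the obstruction to extending it, a class in the invariant part of $H^2(\fm^k/\fm^{k+1}\otimes\cB)$. Rescaling the generators of $\fm$ by $a\in\bC$ gives an element $\xi_a$ with linear term $ax$ and obstruction $a^ko$. Since $\fm$ is supercommutative, $\xi_a\otimes1+1\otimes\xi_b$ is a Maurer--Cartan element for $\cB\otimes\cB$ modulo $\fm^k$. Its image under $\mu$ has linear term $(a+b)x$ and obstruction $(a^k+b^k)o$.

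Choose $a,b$ with $a+b=1$ and $a^k+b^k=0$. The new element has linear term $x$ and extends modulo $\fm^{k+1}$. After finitely many steps we obtain an algebra map $\Sym\fv\to\cB\to\cA$.

On cohomology this map is surjective on indecomposables, hence surjective. It is bijective by Corollary \ref{c:poly}. Both algebras are coconnective, so the map is an isomorphism.
\end{proof}

\section{Bundles on the real projective line}\label{s:bun}
Assume that $G(\bR)$ is connected. Theorems 1.1 and 1.2 of \cite{CN} give equivalences between three categories of constructible complexes: those on $G(\cO)\backslash\Gr$, on $G(\bC[\![t]\!])\backslash X(\bC(\!(t)\!))$, and on $\Bun_G(\bP^1_\bR)$. The equivalences commute with Hecke operators, and the first is $t$-exact. Write $D_c$ for the images of $D(G)$ in the last two categories.

\begin{proof}[Proof of Theorem \ref{main3}]
Composing with Theorem \ref{t:derived} gives
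\[
D_c\bigl(G(\bC[\![t]\!])\backslash X(\bC(\!(t)\!))\bigr)\simeq D_c\bigl(\Bun_G(\bP^1_\bR)\bigr)\simeq\bigoplus_{n=0,1}\Perf_U(\Sym\fv)_n .\qedhere
\]
\end{proof}

The Hecke operator of $\IC_\lambda$ is convolution with $\Psi(\IC_\lambda)$. By Lemma \ref{l:spec} it becomes the tensor product with a graded representation of $\check H$. The irreducible local systems on spherical orbits that are matched in the untwisted case of \cite{CY3} are labelled by the simple $U$-modules with $n\in\{0,1\}$.

\section{Examples}\label{s:ex}
\subsection{Simple groups}
The table is obtained by inserting the root multiplicities in \eqref{eq:v}. It lists the nontrivial constituents of $\fv$, with their degrees in parentheses. Here $\wedge^2_0$ is the primitive part of $\wedge^2\std$.

{\small
\[
\begin{array}{l|l|c|l}
G&\operatorname{Lie}\check H_{\mathrm{der}}&\text{odd pairs}&\fv\\\hline
\text{split of semisimple rank }r&\check{\mathfrak g}_{\mathrm{der}}&2r&\text{none}\\
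\text{complex simple group}&\text{its dual}&0&\mathrm{ad}(2)\\
\GL_n(\mathbb H)&\Sl_n&0&\mathrm{ad}(4)\\
\mathrm U(p,p)&\fsp_{2p}&2&\wedge_0^2(2)\\
\mathrm U(p,p+k),\ k>0&\fsp_{2p}&0&\wedge_0^2(2),\ \std(k+1)^{\oplus2}\\
\mathrm{Sp}(p,p)&\fsp_{2p}&1&\wedge_0^2(4),\ \std(3)\\
\mathrm{Sp}(p,p+k),\ k>0&\fsp_{2p}&0&\wedge_0^2(4),\ \std(2k+1),\ \std(2k+3)\\
\SO(p,p+k),\ k>0\text{ even}&\mathfrak{so}_{2p+1}&2p-2&\std(k)\\
\SO(p,p+k),\ k>1\text{ odd}&\fsp_{2p}&2p-1&\std(k)\\
\SO^*(4p)&\fsp_{2p}&2&\wedge_0^2(4)\\
\SO^*(4p+2)&\fsp_{2p}&0&\wedge_0^2(4),\ \std(3)^{\oplus2}\\
E_{6(2)},\ E_{7(-5)},\ E_{8(-24)}&\mathfrak f_4&4&\bC^{26}\text{ in degree }2,\,4,\,8\\
E_{6(-14)}&\fsp_4&0&\wedge_0^2(6),\ \std(5)^{\oplus2}\\
E_{6(-26)}&\Sl_3&0&\mathrm{ad}(8)\\
E_{7(-25)}&\fsp_6&2&\wedge_0^2(8)\\
F_{4(-20)}&\Sl_2&0&\std(5),\ \std(11)
\end{array}
\]}

\subsection{$\mathrm U(p,q)$ case}
For $p<q$ there are no odd generators, and Theorem \ref{main2} gives the category found in \cite{CDMN}. For $\mathrm U(1,1)$ all $p_i$ vanish. So $\Sat_0$ is the category of $\mathrm{SL}_2$-equivariant modules over $\wedge(\bC^2\oplus\bC^2)$, and $\fv$ is a line in degree $2$. Koszul duality turns the exterior algebra into the factor $T^*\mathbb A^2[1]$ of \cite{CDMN}.

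\subsection{$\mathrm{PGL}_2(\bR)$ case}
Here $\fv=0$, $J_i=K_2=1$ and $K_1=(-1)^{h_\alpha}$. On the odd component $p_1=1$ and $p_2=0$. Removing the Clifford algebra on $e_1,f_1$ leaves two copies of the category of $\mathrm{SL}_2$-equivariant $\wedge(\bC^2)$-modules, one for each character of $\pi$. This category is the principal block of quantum $\mathrm{SL}_2$ at $\sqrt{-1}$, as in \cite{MT}.

\end{document}
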